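# Dynamics of the Outer Billiard about Fermat Ovals: Unbounded and Oscillating Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Moser and Douady, the outer billiard about a sufficiently smooth oval of positive curvature has only bounded orbits. We prove that real-analyticity and strict convexity do not suffice. For every sufficiently large $k$, each tangent line of the curve
$$X^{2k}+Y^{2k}=1$$
contains a point whose orbit tends to infinity, and a point whose orbit is oscillating.

The points of zero curvature make the dynamics near infinity asymptotically self-similar. A distortion estimate excludes invariant curves at one scale, and renormalization carries this obstruction to all scales. The proof does not use a computer.

## 1. Introduction

The outer billiard about a convex body $K\subset\mathbb R^2$ reflects an exterior point in the point where its tangent line touches $K$. Moser [12, 13] proposed this map as a model for the stability problem of celestial mechanics, and popularized Neumann's question of whether an orbit can be unbounded.

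All orbits are bounded if $\partial K$ is $C^6$ and has positive curvature [12, 5]. They are also bounded for quasi-rational polygons (see [7]). Unbounded orbits were first found by Schwartz, for the Penrose kite [14] and then for all irrational kites [15]. Dolgopyat and Fayad found them for the half-disc [4].

These tables have corners and straight sides. Boyland [3] singled out the strictly convex case as a central open problem. Recently Sorrentino [16] proved that a $C^1$-generic centrally symmetric strictly convex table has escaping orbits. That result gives neither a specific table nor higher regularity.

In this paper we settle the question for *real-analytic* tables, by explicit algebraic examples. An analytic curve cannot be modified locally, so invariant curves cannot be destroyed by adding bumps. They have to be excluded for one given map.

Our use of self-similarity is suggested by the work of Gaidashev and Johnson [6] on the universal area-preserving period-doubling map. They establish a connection at one scale, reproduce it at all scales by renormalization, and chain the connections into unbounded and oscillating orbits. Here the self-similar object is the kick that a distant orbit receives from a flat point of the table. The return maps near infinity are close to
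$$x_{n+1}-2x_n+x_{n-1}=\eta\,\psi(x_n),\qquad \psi(x)\sim \operatorname{sgn}(x)|x|^{\alpha},\quad \alpha=\frac1{2k-1},\tag{1.1}$$
with $\eta\to0$. Near a resonance, renormalization reproduces this family with a larger $\eta$.

For $\alpha=0$, (1.1) is the sawtooth map, which can have invariant curves (cf. [2]). For small $\alpha>0$, an invariant curve would contain an almost vertical arc whose orbit focuses almost to a point. We show that the positivity of $\psi'''$ forbids this.

Several tools are borrowed. Lemma 5.1 is a form of Birkhoff's argument on invariant open sets. Sub- and supersolutions, which replace the covering relations of [6], are due to Angenent [1] and were used for outer billiards in [3]; the resulting shadowing goes back to Mather [11]. Return maps at infinity appear in [4], renormalization of commuting pairs in [10], and the Wronskian form of the linearized equation in [9].

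The paper is organized as follows. Sections 2 and 3 introduce the map and the model, and Section 4 states the results. Section 5 constructs the orbits in the absence of invariant curves. Section 6 reduces the billiard to (1.1). Section 7 contains the distortion estimate, and Section 8 treats weakly coupled scales. Sections 9 and 10 exclude invariant curves for (1.1).

## 2. The outer billiard about a Fermat oval

Let $K=\{X^{2k}+Y^{2k}\le1\}$, $k\ge2$, and $\alpha=1/(2k-1)$. The boundary of $K$ is analytic and strictly convex. Its support function is
$$H(X,Y)=\big(|X|^{1+\alpha}+|Y|^{1+\alpha}\big)^{1/(1+\alpha)}.$$

Let $J$ be the rotation by $\pi/2$, $e_\theta=(\cos\theta,\sin\theta)$ and $\gamma(\theta)=J\nabla H(e_\theta)$. Every exterior point lies on exactly one *backward ray* $\gamma(s)+\ell^-e_s$ and one *forward ray* $-\gamma(t)+\ell^+e_t$, where $\ell^\pm>0$ and $0<t-s<\pi$. We label the point $(s,t)$ and call $t-s$ its *step*.

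The function $\ell^+(s,t)$ increases in $s$, and $\ell^-(s,t)$ decreases in $t$; both range over $(0,\infty)$. For small steps, $H$ and $\ell^\pm$ are comparable to $1/(t-s)$.

The outer billiard map is $\Phi=-S$, where
$$S(-\gamma(\theta)+\ell e_\theta)=\gamma(\theta)+\ell e_\theta .$$
Since $\Phi^n=(-1)^nS^n$, it is enough to study the area-preserving homeomorphism $S$. Its orbits are the solutions of
$$\ell^+(\theta_{n-1},\theta_n)=\ell^-(\theta_n,\theta_{n+1}).\tag{2.1}$$
The map $S$ commutes with $J$. Reflection in the $X$-axis conjugates it to $S^{-1}$, and acts on sequences by $\theta_n\mapsto-\theta_{-n}$.

Each iteration has the form $z-w\mapsto z+w$, where $z=\ell e_\theta$ and $w=J\nabla H(z)$.

**Lemma 2.1.** *Let $r=H(z)$ be large and let $D$ be the distance from $z$ to the coordinate axes. Then*
$$|H(z+w)-H(z-w)|\le Cr^{-\alpha}(1+D)^{\alpha-2},\qquad |H(z+sw)-H(z)|\le Cr^{-\alpha}(1+D)^{\alpha-1}$$
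*for $|s|\le1$. In particular, $H$ changes by $O(1)$ during one revolution.*

*Proof.* Since $\nabla H(z)\cdot w=0$,
$$H(z+w)-H(z-w)=\int_{-1}^1\big(\nabla H(z+sw)-\nabla H(z)\big)\cdot w\,ds.\tag{2.2}$$
Away from the axes, the second and third derivatives of $H$ are $O(r^{-\alpha}D^{\alpha-1})$ and $O(r^{-\alpha}D^{\alpha-2})$. For bounded $D$, the gradient varies by $O(r^{-\alpha})$ along the segment. This gives both estimates.

In each octant the orbit moves transversally to the adjacent axis, at a speed bounded below. Hence $D$ falls in any given unit interval $O(1)$ times per revolution, and the first estimate is summable. □

## 3. Some notation and definitions

Write $[x]^\alpha=\operatorname{sgn}(x)|x|^\alpha$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Set
$$\psi(x)=\lim_{n\to\infty}\Big(\sum_{|i|\le n}[x+i]^\alpha-2xn^\alpha\Big).\tag{3.1}$$
For $|x|\le1/2$ the error after $n$ terms is $O(n^{\alpha-1})$. The function $\psi$ is continuous, odd and $1$-periodic. Termwise differentiation gives, uniformly for small $\alpha$,
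$$\begin{gathered}\psi'=\alpha\|x\|^{\alpha-1}+\beta_0(x),\qquad \beta_0=-2+O(\alpha),\qquad |\beta_0'|\lesssim\alpha,\\ |\psi''|\lesssim\alpha\|x\|^{\alpha-2},\qquad\psi'''\asymp\alpha\|x\|^{\alpha-3}.\end{gathered}\tag{3.2}$$

**Definition 3.1.** An increasing homeomorphism $f$ of $\mathbb R$ is *reversible* if $f^{-1}(x)=-f(-x)$. Let $0<\eta\le\alpha^{-1/2}$. A reversible $f$ is *$\eta$-admissible* if $f(x+1)=f(x)+1$ and the function $\varphi(x)=f(x)+f^{-1}(x)-2x$ satisfies
$$|\varphi-\eta\psi|\le\varepsilon:=(\alpha\eta)^{20}.$$

Such a map describes an approximate invariant curve of (1.1). Since $f+f^{-1}$ increases and $\psi(1/4)=-\psi(3/4)=1/2+O(\alpha)$, necessarily $\eta\le2$ for small $\alpha$.

**Definition 3.2.** A *barrier* is a reversible $f$ with $f(\theta+\pi/2)=f(\theta)+\pi/2$ such that $\theta_n=f^n(\theta)$ is an orbit of $S$ for every $\theta$.

In Sections 2, 5 and 6, constants may depend on $k$. In Sections 7–10, the constants in $\lesssim$, $\asymp$, $O(\cdot)$ are absolute, and $o(1)$ tends to $0$ as $\alpha\to0$, uniformly in $\eta$ and $f$. We often use that $x^\alpha=(1+o(1))y^\alpha$ when $x/y$ lies between two fixed powers of $\alpha$.

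## 4. Statement of the main results

The first theorem describes the billiard.

**Main Theorem 1.** *There is $k_0$ such that for every $k\ge k_0$ the outer billiard $\Phi$ about $X^{2k}+Y^{2k}=1$ has the following properties, for some $R=R(k)$:*

1) *every tangent line contains a point $x$ with $|\Phi^n(x)|\to\infty$ (an escaping orbit);*
2) *every tangent line contains a point $x$ with $\limsup|\Phi^n(x)|=\infty$ and $\liminf|\Phi^n(x)|<R$ (an oscillating orbit);*
3) *no invariant Jordan curve encloses the disc of radius $R$.*

It rests on a statement about the model, valid for arbitrarily small coupling.

**Main Theorem 2.** *If $\alpha>0$ is sufficiently small, there is no $\eta$-admissible map for any $\eta$.*

## 5. Topological tools

### 5.1 Chains and barriers

A *slide* moves a point towards $K$ along its forward ray. A *chain* is a finite orbit in which a slide is allowed before each iteration. A slide or an iteration increases $H$ by at most a constant.

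**Lemma 5.1.** *Let $R$ be large. Either chains starting in $\{H<R\}$ reach arbitrarily large values of $H$, or there is a barrier on which $H\ge R$.*

*Proof.* Let $U$ be the open set of points obtained from $\{H<R\}\setminus K$ by slides and iterations, and suppose it is bounded. The set $S(U)\subset U$ has the same area as $U$, so it is dense in $U$. Hence the closure $V$ of $U$ in the exterior of $K$ satisfies $S(V)=V$. It is closed under slides, and therefore also under slides along backward rays.

It follows that $V=\{t\ge f(s)\}=\{s\le g(t)\}$ with $f,g$ nondecreasing. Invariance gives
$$\ell^+(g(\theta),\theta)=\ell^-(\theta,f(\theta)).$$
A jump of $g$ would raise the left side, and a jump of $f$ would lower the right side. So both functions are continuous, $g=f^{-1}$, and (2.1) holds along $f$.

Finally, $V$ is the smallest closed set that contains $\{H<R\}\setminus K$ and is invariant under $S^{\pm1}$ and both kinds of slides. It therefore has the symmetries of the square, and $f$ is a barrier. □

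### 5.2 Sub- and supersolutions

Put $E^\pm(s,t)=2\arctan(1/\ell^\pm(s,t))$ if $0<t-s<\pi$, and $E^\pm(s,t)=t-s$ otherwise. A sequence is a *subsolution* if
$$E^-(\theta_n,\theta_{n+1})-E^+(\theta_{n-1},\theta_n)\ge0\tag{5.1}$$
at all interior indices, a *supersolution* if the reverse inequality holds, and a *solution* if equality holds. Chains are subsolutions. A solution is either an orbit or has a constant step outside $(0,\pi)$.

**Lemma 5.2** (cf. [1]). *Let $\underline\theta\le\overline\theta$ be a subsolution and a supersolution indexed by $n\ge0$, and let $\theta_0\in[\underline\theta_0,\overline\theta_0]$. Among the subsolutions below $\overline\theta$ that start at $\theta_0$ there is a largest one. It is a solution and lies above $\underline\theta$.*

*Proof.* The left side of (5.1) is continuous and increases in $\theta_{n\pm1}$. Thus the class contains $\underline\theta$ with its first term replaced by $\theta_0$, and the supremum of the class is a subsolution. If the inequality were strict at $n$, then $\theta_n<\overline\theta_n$ by monotonicity, and $\theta_n$ could be raised. □

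In the rest of this section we assume:

**(NB)** for some $R_0$ there is no barrier on which $H\ge R_0$.

**Lemma 5.3.** *For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. Any two points with steps less than $\epsilon'$ can be joined, modulo $2\pi$, by a subsolution with steps in $(0,\epsilon)$, and also by such a supersolution.*

*Proof.* We first join $x$ to $y=(s,t)$ when $H(y)$ is large and $H(x)\ge CH(y)$. Follow the orbit of $x$ until $\theta_{n+1}\le s<\theta_{n+2}$, for a suitable lift of $s$. By Lemma 2.1 the steps so far are $O(1/H(x))$. The sequence $\dots,\theta_n,s,t$ is then a subsolution if $C$ is large.

Now let $x,x'$ be the given points. By Lemma 5.1, some chain leads from $\{H<R\}$ to a point $y'$ with $H(y')\ge CH(x')$. Here $R\ge R_0$ is large in terms of $\epsilon$. Discard the part of the chain up to its last visit to $\{H<R\}$. The rest starts at a point $y$ with $H(y)=R+O(1)$. If $\epsilon'$ is small, we can join $x$ to $y$ and $y'$ to $x'$.

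The reflection $\theta_n\mapsto-\theta_{-n}$ turns subsolutions into supersolutions. □

**Proposition 5.4.** *(NB) implies the conclusions of Main Theorem 1.*

*Proof.* Since $H$ grows at most linearly along an orbit and the harmonic series diverges, we have:

$(*)$ after a step $\ge\epsilon$, an orbit turns by more than $\pi$ within $q(\epsilon)$ iterations.

By the intermediate value theorem, for each $n$ there is an orbit $y^n$ with $y^n_0=0$ and $y^n_n=\pi/2$. It is symmetric about both of these times, so $y^n_{i+2n}=y^n_i+\pi$. By $(*)$, its steps tend to $0$ uniformly as $n\to\infty$. Fix $n_*$ so large that Lemma 5.3 applies to all $y^n$ with $n\ge n_*$.

Take integers $n_i\ge n_*$ and times $T_1<T_2<\cdots$. Let $\overline\theta$ follow a translate of $y^{n_i}$ during $[T_i,T_{i+1}]$, after an initial transition along a supersolution. Define $\underline\theta$ likewise, using $y^{n_i+1}$ and subsolutions.

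The duration and displacement of a transition are bounded in terms of $n_{i-1}$ and $n_i$. Between transitions, $\overline\theta-\underline\theta$ grows linearly. So, if the sequences start far apart and the $T_i$ grow fast enough, then $\underline\theta\le\overline\theta$, and any sequence between them has mean step in $[\pi/4n_i,\pi/n_i]$ on $[T_i,T_{i+1}]$. Lemma 5.2 gives such an orbit $\theta$ with any prescribed $\theta_0$.

If $n_i=n_*$ for odd $i$ and $n_i\to\infty$ for even $i$, this orbit is oscillating. This proves 2), and 3) follows.

Now let $n_i=n_*+i$, and choose the transitions so that the steps of $\overline\theta$ tend to $0$. Fix $q$ and put $z_n=\theta_{n+q}-\pi/2$. Then $z_n\le\overline\theta_n$ for all large $n$. Since $\theta_n=o(n)$, there are arbitrarily large $m$ with $z_m\le\theta_m$.

For such an $m$, the sequence equal to $\theta_n$ for $n\le m$ and to $\max(\theta_n,z_n)$ for $n\ge m$ is a subsolution below $\overline\theta$. By maximality, $\theta_{n+q}\le\theta_n+\pi/2$ for all $n\ge m$. As $q$ is arbitrary, $(*)$ shows that the steps tend to $0$. This proves 1). □

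## 6. Renormalization at infinity

The following lemma will be used twice. Its constants depend only on those in its hypotheses.

**Lemma 6.1.** *Let $F$ and $L$ be commuting reversible maps, $I=[-v/2,v/2]$, $F(-v/2)=v/2$, and let $\zeta$ be small. Suppose that $F(x)=x+v+O(\zeta v)$ on an interval of length $O(v)$ containing $I$ and $L^{\pm1}(I)$, and that for some $c$*
$$L(x)+L^{-1}(x)=cx+v\eta_1\psi(x/v)+O(\zeta v),\qquad x\in I.$$
*Then there is a reversible $f_1$, commuting with $x\mapsto x+1$, such that $f_1+f_1^{-1}-2x=\eta_1\psi+O(\zeta)$.*

*Proof.* At $x=v/2$ the left side equals $F(y)-y$, where $y=L(-v/2)$. Since $\psi(1/2)=0$, we get $c=2+O(\zeta)$.

Put $h(x)=x/v$ on $I$, and extend $h$ to the $L$-invariant interval $\bigcup_i F^i(I)$ by $h\circ F=h+1$. Then $h$ is odd, and $h(x)=x/v+O(\zeta)$ on $L^{\pm1}(I)$. Take $f_1=hLh^{-1}$. □

**Proposition 6.2.** *Let $\alpha<1/300$. If there is a barrier on which $H$ is sufficiently large, then there is an admissible map.*

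*Proof.* Let $\vartheta$ be the angular coordinate with $d\vartheta=(x\times dx)/H^2$ that vanishes on the positive $X$-axis. It increases by a constant $\vartheta_0$ across each quadrant. On the segment $z+sw$ we have $x\times dx=H(z)\,ds$.

Consider the midpoints $z_0,\dots,z_n$ of an orbit segment that crosses one quadrant, up to $O(1)$ iterations at each end. Let $E\asymp r$ be the value of $H$ where the orbit is nearest to the diagonal. By Lemma 2.1, $|H-E|\le Cr^{-\alpha}(1+D_i)^{\alpha-1}$ during the $i$-th iteration, and these bounds have sum $O(1)$. Therefore
$$\vartheta(z_n)-\vartheta(z_0)=2n/E+O(r^{-2}).\tag{6.1}$$
The crossing thus takes $\vartheta_0E/2+O(1)$ iterations. A barrier preserves order, so this number is the same, up to $O(1)$, for all its orbits. Hence $H=r+O(1)$ on the barrier, for some $r$.

Let $F$ be the barrier in the coordinate $t=r\vartheta/2$. Then $F(t)=t+1+O(1/r)$. Put $L=F^n-r\vartheta_0/2$, where $n$ is chosen so that $L(0)=O(1)$. The maps $F$ and $L$ are reversible and commute. By (6.1), for bounded $t$,
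$$L(t)+L^{-1}(t)-2t=-\tfrac12\vartheta_0(E_+-E_-)+O(1/r),\tag{6.2}$$
where $E_\pm$ are the values of $E$ in the quadrants after and before the $X$-axis.

Let $|t|\le2/3$ and $n_0=\lfloor r^{1/10}\rfloor$. The iterations with $|i|>n_0$ contribute $O(n_0^{\alpha-1})$ to $E_+-E_-$. For $|i|\le n_0$ the ordinate of $z_i$ is $Y_i=2(t+i)+O(n_0^2/r)$, and $Y_0=2t(1+O(1/r))$. Near these points,
$$\partial_XH=1+O(n_0/r),\qquad\partial_YH=r^{-\alpha}[Y]^\alpha(1+O(1/r)).$$
By (2.2), the $i$-th iteration changes $H$ by
$$r^{-\alpha}\int_{-1}^1\big([2(t+i)+s]^\alpha-[2(t+i)]^\alpha\big)\,ds+O(n_0^3/r).$$
Summing and using (3.1), we get $E_+-E_-=-2^{1+\alpha}r^{-\alpha}\psi(t)+O(r^{-1/11})$.

Now (6.2) gives the hypothesis of Lemma 6.1, with $v=1+O(1/r)$, $\eta_1=\vartheta_0(2/r)^\alpha$ and $\zeta=r^{-1/11}$. Since $20\alpha<1/11$, the error is less than $(\alpha\eta_1)^{20}$ for large $r$. □

Thus Main Theorem 2 implies (NB) for large $k$, and hence Main Theorem 1. It remains to prove Main Theorem 2.

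## 7. Distortion tools

From now on $f$ is $\eta$-admissible.

**The error $\varepsilon$.** All orbit segments below have length $O(1/\eta)$. The difference $\varphi-\eta\psi$ produces sums of terms $O(\varepsilon)$ along these segments, multiplied at worst by a resistance (defined below) of size $O(\eta^{-4})$. They are compared with quantities $\gtrsim\alpha\eta^4$. They are therefore negligible, and we omit them from the formulas.

A *band* is a sequence of intervals $I_n=f^n(I_0)$. Let $m_n=|I_n|$ and $\ell_n=\max_{I_n}\|x\|$. For an orbit in the band, let $\xi_n\in[0,1]$ be its relative position in $I_n$, and define its *flux*
$$W_n=m_nm_{n+1}(\xi_{n+1}-\xi_n).$$
Applying $f+f^{-1}=2x+\varphi$ to the orbit and to the endpoints gives
$$W_n-W_{n-1}=g_n(\xi_n).\tag{7.1}$$
Here $g_n(\xi)$ is $m_n$ times the difference between $\varphi$ and its chord over $I_n$, at relative position $\xi$. Let $\sigma_n$ be an upper bound for $|g_n|$. By (3.2) we may take
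$$\sigma_n\asymp\alpha\eta\,m_n^3\ell_n^{\alpha-2}\qquad\text{if } m_n\le\ell_n/2.\tag{7.2}$$

Given a reference time $t$, the *resistance* $r_n$ is the sum of $1/(m_lm_{l+1})$ over the steps between $n$ and $t$.

**Lemma 7.1.** *Let $B=\sum_{0<n<t}\sigma_nr_n$. For every orbit in the band and $0\le n\le t$,*
$$|W_0|\le\frac{1+B}{r_0},\qquad |\xi_t-\xi_n|\le(1+B)\frac{r_n}{r_0}+\sum_{0<l<t}\sigma_l\min(r_l,r_n),$$
$$\Big(\sum_{0\le l<t}\frac{W_l^2}{m_lm_{l+1}}\Big)^{1/2}\le\frac{1+B}{\sqrt{r_0}}+\sum_{0<l<t}\sigma_l\sqrt{r_l}.$$

*Proof.* Summing (7.1) twice gives
$$\xi_t-\xi_n=r_nW_0+\sum_{0<l<t} g_l(\xi_l)\min(r_l,r_n).$$
Take $n=0$ and use $|\xi_t-\xi_0|\le1$ to get the first two bounds. The third follows from Minkowski's inequality. □

The next lemma is the obstruction to invariant curves. It says that a band cannot be pinched at both ends.

**Lemma 7.2.** *Let $\delta<D\le\alpha^{-C}\delta$ and $a=\eta\delta^\alpha$. Consider a band over $[0,T]$ with reference time $0<t<T$. Call a time $0<n<T$ near if $\ell_n\le D$, and far otherwise. Put*
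$$P=\alpha a\sum_{\rm near}m_n^4\ell_n^{-3}.$$
*For small $\alpha$, the following cannot all hold:*

1) *the $I_n$, $0<n<T$, avoid $(-\delta,\delta)+\mathbb Z$, and the near ones cover each point of $\mathbb R/\mathbb Z$ at most twice;*
2) *$r_0,r_T\gtrsim1/(a\delta)$, and $r_n\lesssim1/(am_n)$ for near $n$;*
3) *$a\delta=o(P)$, $\sum_{\rm far}\sigma_nr_n=o(1)$ and $\big(\sum_{\rm far}\sigma_n\sqrt{r_n}\big)^2=o(P)$.*

*Proof.* Let $\Lambda=\log(1/\alpha)$. By 1), $\sum_{\rm near}m_n/\ell_n\lesssim\Lambda$. For near $n$ we may take $\sigma_n\lesssim\alpha\Lambda a\,m_n^3\ell_n^{-2}$. This follows from (7.2) if $m_n\le\ell_n/2$. Otherwise it holds because $\psi+2x$ varies by $O(\alpha\Lambda\ell_n^\alpha)$ on $I_n$.

By 2) and the Cauchy–Schwarz inequality,
$$\sum_{\rm near}\sigma_nr_n\lesssim\alpha\Lambda^2,\qquad\Big(\sum_{\rm near}\sigma_n\sqrt{r_n}\Big)^2\lesssim\alpha^2\Lambda^2a\sum_{\rm near}\frac{m_n^4}{\ell_n^3}\sum_{\rm near}\frac{m_n}{\ell_n}\lesssim\alpha\Lambda^3P.$$
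Apply Lemma 7.1 to $[0,t]$, and with time reversed to $[t,T]$. On both sides $B=o(1)$, and every orbit satisfies
$$\sum_{0\le n<T}\frac{W_n^2}{m_nm_{n+1}}=o(P).\tag{7.3}$$

Let $[n_-,n_+]$ consist of the $n\le t$ with $r_n\le r_0/100$ and the $n\ge t$ with $r_n\le r_T/100$. Take the two orbits with $\xi_t=1/3$ and $\xi_t=2/3$. On $[n_-,n_+]$ their relative positions stay within $1/10$ of these values. Moreover,
$$|W_{n_--1}|\le|W_0|+100B/r_0\lesssim a\delta,$$
and likewise $|W_{n_+}|\lesssim a\delta$.

Put $b(\xi)=\xi(1-\xi)$. Summation by parts, (7.1) and (7.3) give, for each of the two orbits,
$$\sum_{n_-}^{n_+}\frac{g_n(\xi_n)}{b(\xi_n)}=O(a\delta)+O\Big(\sum|W_n||\xi_{n+1}-\xi_n|\Big)=o(P).\tag{7.4}$$
If $I_n=[x,x']$ and the orbit is at $y$, then $g_n/b=-m_n^3\varphi[x,y,x']$, a second divided difference. Subtract the two identities (7.4). The terms become third divided differences, so $\psi'''\gtrsim\alpha\|x\|^{\alpha-3}$ yields
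$$\alpha a\sum_{n_-}^{n_+}m_n^4\ell_n^{-3}=o(P).$$

Near times outside $[n_-,n_+]$ have $m_n\lesssim\delta$ by 2). They contribute $O(a\delta)$ to $P$. Hence $P=o(P)$, a contradiction. □

## 8. The weakly coupled scales

Subtracting an integer from $f$, and inverting it if necessary, we assume that its rotation number $\omega$ lies in $[0,1/2]$. Let $p_i/q_i$ be the convergents, with $q_{-1}=0$, $p_{-1}=q_0=1$. If $\omega=p_i/q_i$, put $q_{i+1}=\infty$.

Set $F_i=f^{q_i}-p_i$ and $h_i=|q_i\omega-p_i|$. Recall that $q_ih_{i-1}+q_{i-1}h_i=1$, so that $1/(2q_i)\le h_{i-1}\le1/q_i$.

Let $\mu$ be an invariant probability measure, lifted to $\mathbb R$. The signed measure of $[x,f^n(x)-p)$ is $n\omega-p$. A *gap of level $i$* is a half-open interval between $x$ and $F_i(x)$; it has measure $h_i$. We use the Denjoy–Koksma inequality [8]:
$$\Big|\sum_{n<q_i}g(f^nx)-q_i\int g\,d\mu\Big|\le\operatorname{Var}g.\tag{8.1}$$
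This is Koksma's inequality in the coordinate defined by $\mu$. It holds also for rational $\omega$, up to the last convergent.

The *coupling at level $i$* is $\kappa_i=\eta q_i^{2-\alpha}$. Fix $\beta=1/200$, and let $j$ be the first index with
$$\kappa_{j+1}\ge\alpha\,(q_{j+1}/q_j)^{-\beta}.\tag{8.2}$$
Minimality of $j$ gives, for $i<l\le j$,
$$\kappa_{i+1}\le\kappa_l<\alpha,\qquad(q_l/q_i)^\beta\le\kappa_{i+1}^{-2}.\tag{8.3}$$

**Lemma 8.1.** *Let $l\le j$. Put $q=q_l$, $\kappa=\kappa_l$, $\rho=1/(2q)$ and $\lambda=\sqrt{2\kappa}/q$.*

1) *An interval has length $O(\rho)$ if and only if its interior has measure $O(\rho)$. We call such intervals short. Modulo $1$, any $q$ consecutive points of an orbit visit a short interval $O(1)$ times, and visit every interval of length $C\rho$.*

2) *For a band of short intervals and $0\le n\lesssim1/\lambda$, there are numbers $G_n=1+o(1)$, with $G_0=G_1=1$ and $G_n-1=O(n\kappa^{9/10}/q)$, such that $y_n=G_nm_{n+1}-G_{n+1}m_n$ satisfies*
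$$y_n-y_{n-1}=(1+o(1))\nu_n-(1+o(1))\lambda^2m_n,\qquad\nu_n=\alpha\eta\int_{I_n}\big(\|x\|^{\alpha-1}-\rho^{\alpha-1}\big)_+dx.\tag{8.4}$$
*In particular, $\hat m_n=m_n/G_n$ has increments $(1+o(1))y_n$.*

3) *Suppose $\kappa<\alpha$. If $|n|\le2q$ and $|n\omega-p|\lesssim\rho$, then $f^n(x)-x-p=n\omega-p+O(\sqrt\kappa\rho)$. If $0<|n|<q$, then $\|f^n(x)-x\|\ge h_{l-1}-O(\sqrt\kappa\rho)$.*

4) *If $l<j$, every gap of level $l$ has length $h_l(1+e)$ with $|e|\le\kappa_{l+1}^{2/5}$.*

*Proof.* We use induction on $l$. The constants in 1)–3) depend only on part 4) at earlier levels, and so do not grow.

*Step 1.* Gaps of level $l-1$ have length and measure $\asymp\rho$. Together with (8.1) for indicator functions, this gives 1).

*Step 2.* Let $\chi_l=\alpha\max(\|x\|,\rho)^{\alpha-1}+\beta_0(x)$. Since $\int\psi'=0$, its Lebesgue mean is $-2(1-\alpha)\rho^\alpha$.

Fill the interval between $0$ and $x$, $|x|\le1/2$, greedily with gaps of levels $0,\dots,l-1$. The gaps of level $i$ have total length $\lesssim\min(|x|,1/q_i)$, and the remainder is short. So the distribution functions of $\mu$ and of Lebesgue measure differ at $x$ by
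$$O\Big(\rho+\sum_{i<l}\kappa_{i+1}^{2/5}\min(|x|,1/q_i)\Big).$$
Integrate by parts, using $|\chi_l'|\lesssim\alpha\max(\|x\|,\rho)^{\alpha-2}$. By (8.3),
$$\Big|\int\chi_l\,d\mu-\int\chi_l\,dx\Big|\lesssim\alpha q^{-\alpha}\Big(1+\sum_{i<l}\kappa_{i+1}^{2/5}\Big(\frac q{q_i}\Big)^\alpha\Big(1+\log\frac q{q_i}\Big)\Big)\lesssim\alpha q^{-\alpha}.$$
As $\operatorname{Var}\chi_l\lesssim\alpha q^{1-\alpha}$, (8.1) gives
$$\sum_{n<q}\chi_l(f^nx)=-2q^{1-\alpha}(1+O(\alpha)).\tag{8.5}$$

Let $s_i$ be the supremum of the absolute values of Birkhoff sums of $\chi_i$ of length at most $q_i$. Write $\chi_{i+1}=\chi_i+(\chi_{i+1}-\chi_i)$. For the first term use (8.5) on complete blocks of length $q_i$. The second term is nonnegative, so its sums are bounded by a sum of length $q_{i+1}$. We obtain $s_{i+1}\le s_i+Cq_{i+1}q_i^{-\alpha}$. Hence, by (8.3), for $l\ge1$,
$$\eta qs_l\lesssim\kappa+\kappa\sum_{i<l}(q_{i+1}/q)^{1-\alpha}(q_{i+1}/q_i)^\alpha\lesssim\kappa^{9/10}.\tag{8.6}$$

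*Step 3.* If $\bar\chi_n$ is the average of $\chi_l$ over $I_n$, then
$$m_{n+1}-2m_n+m_{n-1}=\eta\bar\chi_nm_n+\nu_n .$$
By 1) and the bound on $\chi_l'$, replacing point values by the averages $\bar\chi_n$ changes a sum of at most $q$ terms by $O(\alpha q^{1-\alpha})$. Subtracting the mean on each block of $q$ times, (8.5) and (8.6) give
$$\eta\bar\chi_n=-\lambda^2(1+O(\alpha))+A_n-A_{n-1},\qquad A_0=0,\quad|A_n|\lesssim\kappa^{9/10}/q.$$
If $q=1$, then $A\equiv0$.

Put $G_{n+1}=(1+A_n)G_n$. Then
$$G_{n+1}-2G_n+G_{n-1}=(A_n-A_{n-1})G_n+A_{n-1}^2G_{n-1}.$$
Since $A_n^2=o(\lambda^2)$, this proves 2).

*Step 4.* Let $\kappa<\alpha$, and follow a short interval for $\lceil1/\lambda\rceil$ iterations. By 1), any $q$ consecutive iterates have bounded overlap. So by (8.4), $y_n$ varies by $O(\sqrt\kappa\rho^2)$. As $0\le m_n\lesssim\rho$ throughout, we must have $|y_0|\lesssim\sqrt\kappa\rho^2$. Hence $2q$ iterations change the length of a short interval by $O(\sqrt\kappa\rho)$.

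Let $u(x)=f^n(x)-x-p$ be as in 3). Applying the last statement to the interval between $x$ and $x+u(x)$, we see that $u$ varies by $O(\sqrt\kappa\rho)$ along $q$ consecutive orbit points. It also varies by $O(\sqrt\kappa\rho)$ on each short interval, because $f^n$ almost preserves lengths. By 1), $\operatorname{osc}u\lesssim\sqrt\kappa\rho$. Since $\int u\,d\mu=n\omega-p$, the first claim of 3) follows.

For $0<|n|<q$ we have $|n\omega-p|\ge h_{l-1}$ for all $p$. Either the first claim applies directly, or the interval between $x$ and $f^n(x)-p$ contains a gap of level $l-1$. This gives the second claim.

Finally, if $l<j$, then 3) and (8.3) give
$$|e|\lesssim\sqrt\kappa\,q_{l+1}/q_l=\kappa_{l+1}^{1/2}(q_{l+1}/q_l)^{\alpha/2}=o(\kappa_{l+1}^{2/5}).\qquad\square$$

From now on $q,\kappa,\rho,\lambda$ refer to the level $j$. We set
$$N=\lceil\alpha^{-1000}\rceil,\qquad\kappa_*=N^{-1000}.$$

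## 9. The obstruction at one scale

**Proposition 9.1.** *The case $\kappa\ge\kappa_*$ is impossible.*

*Proof.* Put $\delta=\kappa_*^{10}\rho$, $\Delta=(-\delta,\delta)$ and $a=\eta\delta^\alpha$. Then $a\asymp\lambda^2$. By reversibility,
$$|f(\Delta)|-|\Delta|=\varphi(\delta)=(1+o(1))a.\tag{9.1}$$

For each endpoint of $\Delta$, remove from $\Delta$ the first point of its backward orbit that lies in $\Delta$ modulo $1$, if there is one. At most three intervals remain. By (9.1), one of them, $I_0$, has $y_0=m_1-m_0\ge a/4$.

Let $T\le\infty$ be the first positive time at which $I_T$ meets $\Delta$ modulo $1$. If $T<\infty$, the choice of the removed points ensures that $I_T\subset\Delta$ modulo $1$, so $m_T\le2\delta$. By Lemma 8.1(3), $T\ge q$.

The intervals $I_n$, $0\le n<T$, are disjoint modulo $1$. Therefore
$$\sum_{n<T}m_n\le1,\qquad\sum_{0<n<T}\nu_n\le2\eta(\rho^\alpha-\delta^\alpha)=o(a).$$
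Let $T'=\min(T,\lceil C_0/\lambda\rceil)$, where $C_0$ is a large absolute constant. By (8.4),
$$y_n-O(a)\le y_{n'}\le y_n+o(a)\qquad(0\le n\le n'<T').\tag{9.2}$$

As long as $y_n\ge a/8$, we have $m_n\gtrsim m_0+an$. This cannot last until $T'$: it would contradict either $m_T\le2\delta=o(aq)$ or $\sum m_n\le1$. Let $t<T'$ be the first time with $y_t<a/8$.

Then $t\lesssim1/\lambda$, and $|y_n|\lesssim a$ for all $n<T'$ by (9.2). The drop from $y_0$ to $y_t$ forces $\lambda^2\sum_{n\le t}m_n\gtrsim a$. Since $m_n\lesssim\delta+an$, it follows that
$$t\asymp1/\lambda,\qquad m_t\asymp a/\lambda\asymp\sqrt\kappa\rho .$$

By (9.2), $\hat m_n$ is concave up to an error $o(a)$ in its slope. If $T'<T$, then $m_n\gtrsim a/\lambda$ for $t\le n\le T'/2$, which contradicts $\sum m_n\le1$ for large $C_0$. So $T\lesssim1/\lambda$, and the same concavity gives
$$m_n\asymp m_0+an\quad(n\le t),\qquad m_n\asymp m_T+a(T-n)\quad(n\ge t).$$
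In particular $T-t\asymp1/\lambda$. We conclude that $r_0,r_T\gtrsim1/(a\delta)$, and $r_n\lesssim1/(am_n)$ for $0<n<T$.

We apply Lemma 7.2 with $D=\kappa_*^{-10}\rho$. If $j\ge1$, then $q=o(1/\lambda)$. So, by Lemma 8.1(1), some $n\in(t-q,t]$ has $m_n\asymp\sqrt\kappa\rho$ and $\ell_n\lesssim\rho$. For $j=0$, take $n=t$. Hence $P\gtrsim\alpha a\rho\kappa^2$, and $a\delta=o(P)$.

For the far times, (7.2), the bound $m_n\lesssim\rho$ and disjointness give
$$\sum_{\rm far}\sigma_nr_n\lesssim(\rho/D)^{1-\alpha},\qquad\sum_{\rm far}\sigma_n\sqrt{r_n}\lesssim(a\rho)^{1/2}(\rho/D)^{1-\alpha}.$$
All three conditions of Lemma 7.2 hold, a contradiction. □

## 10. Renormalization near a resonance

Assume now that $\kappa<\kappa_*$. By (8.2), $q_{j+1}/q\ge\kappa^{-1/4}$. Thus $h_j\lesssim\kappa^{1/4}\rho$ and $h_{j-1}=(2+o(1))\rho$.

Let $F=F_j$. By Lemma 8.1(3), $F(x)-x=O(\kappa^{1/4}\rho)$. One of the maps $F_{j-1}^{\pm1}$, which we call $Z$, satisfies $Z(x)=x-(2+o(1))\rho$. Let $z=(1+o(1))\rho$ be the solution of $Z(z)=-z$.

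### 10.1 The slow passage

Define $\delta$, $a$, $d$ by
$$a=\eta\delta^\alpha,\qquad d=qa=N^{100}\delta,$$
and put $\Delta=[-\delta,\delta]$. Note that $d\lesssim\kappa\rho$.

For the band of $\Delta$ we have $y_0=\varphi(\delta)=(1+o(1))a$, and $\nu_n=0$ for $0<n<q$ by Lemma 8.1(3). So (8.4) gives
$$F(\delta)+F^{-1}(\delta)=|F(\Delta)|=(1+o(1))d.$$
Inverting $f$ if necessary, we may assume $F(\delta)>\delta$.

Let $x_0$ be the least $x\ge\delta$ with $F(-x)\le x$. Put
$$x_i=F^i(x_0),\qquad u_i=x_i-x_{i-1},\qquad v=u_0.$$
The *standard band* starts at $I_0=[x_{-1},x_0]$. For this band,
$$y_0=(1+o(1))\eta x_0^\alpha.\tag{10.1}$$
Indeed, if $x_0>\delta$, then $I_0=[-x_0,x_0]$ and $y_0=\varphi(x_0)$. If $x_0=\delta$, then $I_0\subset\Delta$ and $u_1=|F(\Delta)|+O(\delta)$, and (10.1) follows from (8.4) over the first $q$ iterations.

We call the times $iq\le n<(i+1)q$ the $i$-th *block*. Put
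$$V(x)=(v^2+q\eta x^{1+\alpha})^{1/2}.$$

**Lemma 10.1.** *The sequence $x_i$ exceeds $1.01\rho$ after $O(\kappa^{-1/2})$ blocks. Until then, the following hold in the $i$-th block:*

1) *for $n\ne iq$, the intervals $I_n$ are at distance at least $0.9\rho$ from $\mathbb Z$, and $\sum_{n\ne iq}\ell_n^{\alpha-2}\lesssim\rho^{\alpha-2}$;*
2) *$y_n=\eta x_i^\alpha\big(1-(x_i/\rho)^{1-\alpha}+o(1)\big)$;*
3) *$m_n\asymp u_i\asymp V(x_i)$ if $i\ge1$.*

*Proof.* Part 1) follows from Lemma 8.1(3). We prove 2) by induction on $n$, for $i\le C\kappa^{-1/2}$.

The intervals $I_q,\dots,I_{iq}$ tile $[x_0,x_i]$. They contribute $\eta(x_i^\alpha-x_0^\alpha)+o(\eta x_i^\alpha)$ to $\sum\nu_l$. The other intervals contribute only when $x_i>\rho/2$, and then $O(\alpha\eta\rho^\alpha)$ in total.

By the inductive hypothesis, $m_l=(1+o(1))u_{i'}+O(q\eta x_{i'}^\alpha)$ in block $i'\le i$. Now $\lambda^2q=(1+o(1))\eta\rho^{\alpha-1}$ and $\kappa i=o(1)$, while $u_i\le2x_i$ and $u_i=o(\rho)$. Hence
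$$\lambda^2\sum_{l\le n}m_l=\eta\rho^{\alpha-1}x_i+o(\eta x_i^\alpha).$$
With (8.4) and (10.1), this gives 2).

Let $\hat u_i=\hat m_{iq}$. For $x_i\le\rho/2$, part 2) gives
$$\hat u_{i+1}^2-\hat u_i^2\asymp q\eta x_i^\alpha(x_{i+1}-x_i).$$
Since $x_{i+1}/x_i\lesssim N^{100}$, summation yields $u_i\asymp V(x_i)$.

By the time $x_i$ reaches $\rho/2$, the quantity $\hat u_i^2$ has gained at least $0.2\,q\eta\rho^{1+\alpha}$. By 2), it can lose at most $0.01\,q\eta\rho^{1+\alpha}$ before $x_i$ reaches $1.01\rho$. So $u_i\asymp V(x_i)$ throughout. For $i\ge1$ we have $x_i\gtrsim d$, hence $q\eta x_i^\alpha\lesssim V(x_i)$, and 3) follows.

Finally, the number of blocks is $\lesssim1+\int_0^{2\rho}dx/V\lesssim\kappa^{-1/2}$, with a constant independent of $C$. □

Put
$$X=\min\big\{\rho,\ (v^2/q\eta)^{1/(1+\alpha)}\big\}.$$
Consider a band that stays within two blocks of the standard one and has comparable lengths, with reference time in the range of Lemma 10.1. In a block at position $x\ge(v+d)/\alpha$, Lemma 10.1 and (7.2) give
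$$\sum_{\rm block}\sigma_n\lesssim\eta V(x)^3x^{\alpha-2},\qquad r_n\lesssim q\max(x,X)\,V(x)^{-3}.\tag{10.2}$$
Each block advances $x$ by $\asymp V(x)$. So, for $y\ge(v+d)/\alpha$, the sum over the blocks beyond $y$ satisfies
$$\sum\sigma_n\sqrt{r_n}\lesssim\eta\sqrt q\int_y^\infty\! V^{1/2}\max(x,X)^{1/2}x^{\alpha-2}\,dx\lesssim\eta\big(qV(y)\max(y,X)\big)^{1/2}y^{\alpha-1}.\tag{10.3}$$
Here the integrand decays at least like $x^{-6/5}$.

### 10.2 Near the separatrix

**Proposition 10.2.** *The case $v\le N^2d$ is impossible.*

*Proof.* During the first $N^{50}$ blocks, $x_i\lesssim N^{100}d$. So the sums of $\nu_n$ and of $\lambda^2m_n$ are $o(a)$ for the standard band, and hence for every band inside it. By (8.4), every interval $\Theta\subset I_0$ satisfies
$$|f^n\Theta|=(1+o(1))\big(|\Theta|+n\,y_0(\Theta)\big)+o(an),\qquad n\le N^{50}q.\tag{10.4}$$

For $N^3\le i\le N^{40}$ we get $u_i=(1+o(1))id$, $x_i\asymp i^2d$ and $r_{iq}\asymp1/(aid)$. The sum (10.3) over the blocks beyond the $i$-th is $O(\sqrt{ad/i})$.

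Apply Lemma 7.1 to the standard band, starting at time $N^3q$. Then $B=O(N^{-3})$, and we obtain:

$(**)$ from time $N^4q$ to the end of the passage, relative positions change by $o(1)$.

Let $\Delta'=\Delta\cap I_0$. It has $y_0=(1+o(1))a$. By (10.4), its iterate fills a fraction $1-o(1)$ of the standard band at time $N^4q$. By $(**)$, this remains true afterwards.

Choose $i$ with $z\in[x_{i-1},x_i]$. Within $O(1)$ blocks of the $i$-th, all $m_n$ equal $(1+o(1))u_i$. So the intervals $F^{i'}(\Delta')$ with $|i'-i|\le2$ almost tile a neighbourhood of $z$. The interval $-ZF^i(\Delta')$ has length $(1+o(1))u_i$ and lies within $o(u_i)$ of $z$. It therefore meets some $F^{i'}(\Delta')$ in an interval of length at least $u_i/3$.

Put $L=F^{i+i'}Z$, which equals $f^T$ up to an integer, for some $T$. By reversibility, $-L$ is an involution. Hence
$$\Theta=\Delta'\cap(-L\Delta')$$
satisfies $L\Theta=-\Theta$, and $f^{T-n}\Theta=-f^n\Theta$ modulo $1$. It is thus enough to estimate the first half of this band. We take $t=\lfloor T/2\rfloor$.

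The interval $F^{i'}\Theta$ is the intersection found above. By $(**)$, the band of $\Theta$ fills at least a quarter of the standard band after time $N^4q$. By (10.4), $|f^n\Theta|\asymp|\Theta|+an$ for $n\le N^{50}q$.

Take $D=x_{N^{40}}$. Conditions 1) and 2) of Lemma 7.2 follow from these estimates, Lemma 10.1(1) and (10.2). The time $N^4q$ alone gives $P\gtrsim\alpha adN^{-8}$, whereas $a\delta=adN^{-100}$.

There are two kinds of far times. Those in blocks beyond the $N^{40}$-th give
$$\sum\sigma_n\sqrt{r_n}\lesssim N^{-20}\sqrt{ad},\qquad\sum\sigma_nr_n\lesssim N^{-40}.$$
The others lie in earlier blocks and are not multiples of $q$. By Lemma 10.1(1), they give
$$\sum\sigma_n\sqrt{r_n}\lesssim N^{140}(d/\rho)^{2-\alpha}\sqrt{ad},\qquad\sum\sigma_nr_n\lesssim N^{120}(d/\rho)^{2-\alpha}.$$
Since $d/\rho\lesssim N^{-1000}$, condition 3) holds too. This contradicts Lemma 7.2. □

### 10.3 The renormalized map

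**Proposition 10.3.** *If $v>N^2d$, there is an $\eta_1$-admissible map with $\eta_1\ge2\eta$.*

*Proof.* Now $I_0=[-v/2,v/2]$. Put
$$n_*=X/v,\quad n_0=\lfloor n_*^{1/5}\rfloor,\quad\zeta=n_*^{-1/6},\quad w=\eta v^{1+\alpha},\quad R=qn_*/v^2.$$
We have $n_*\ge N$. The inequalities $q\eta X^{1+\alpha}\le v^2$ and $X\le\rho$ give
$$wR\le n_*^{-\alpha},\qquad\kappa\lesssim n_*^{-2}.$$

Choose $i$ with $z_0=F^{-i}(z)\in I_0$, and put $L=F^{2i}Z$. This map equals $f^T$ up to an integer, for some $T$, and $L(z_0)=-z_0$. The interval $\Theta=[F^{-2}z_0,F^2z_0]$ satisfies
$$I_0\subset\Theta\subset[-x_2,x_2],\qquad L\Theta=-\Theta .$$
Its band is symmetric in time, as above. Let $M_n=|f^n\Theta|$ and $t=\lfloor T/2\rfloor$. The total resistance $R'$ of this band is $\asymp R$.

*Step 1: the ends of the band.* Let $n'=n_0q$. For the bands of $\Theta$ and of $[-x_2,x_2]$, the $i$-th block contributes $O(w(1+i)^{\alpha-2})$ to $\sum\sigma_n$ when $i\le n_0$. Together with (10.3), this gives
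$$\sum_{0<n\le n'}\sigma_n\lesssim w,\qquad\sum_{n'<n\le t}\sigma_n\sqrt{r_n}\lesssim\zeta w\sqrt R.\tag{10.5}$$
So $B\lesssim1$ in Lemma 7.1, and $|W_n|\lesssim1/R$ for $n\le n'$. During the first $n_0$ blocks, relative positions therefore change by $O(n_0/n_*)$.

By Lemmas 10.1(2) and 8.1(2), $u_i=v(1+O(i/n_*))$ in this range. Consequently, for $|x|\le x_2$ and $i\le n_0$,
$$F^i(x)=x+iv+O(vn_0^2/n_*),\qquad M_{iq}=M_0(1+O(n_0/n_*)).\tag{10.6}$$

*Step 2: the middle of the band.* For $n'<n<T-n'$, Taylor's formula gives
$$g_n(\xi)=\gamma_n\,\xi(1-\xi)+O(\eta M_n^4\ell_n^{\alpha-3}),$$
where $\gamma_n$ is $-\eta M_n^3\psi''/2$ evaluated at the midpoint of the interval. Thus $|\gamma_n|\lesssim\sigma_n$, and $\gamma_{T-n}=-\gamma_n$ by symmetry. The remainders have sum
$$\lesssim\eta\int_{n_0v}^\infty V^3x^{\alpha-3}\,dx\lesssim\zeta w.$$

By Lemma 7.1 and (10.5), $|\xi_n-\xi_{T-n}|\lesssim\sqrt{r_n/R}$. Pairing $n$ with $T-n$, we obtain
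$$W_{T-n'-1}-W_{n'}=O(\zeta w)=O(\zeta/R).$$
Now sum (7.1) twice from each end towards $t$. By (10.5), the terms $g_n$ contribute $O(\zeta wR)$. With Step 1, this gives
$$\xi_T-\xi_0=R'W_{n'}+O(\zeta).\tag{10.7}$$

*Step 3: the new equation.* Let $x\in I_0$. The flux $W_0$ is $M_0f(x)$ plus an affine function of $x$. By (10.6) and (3.2), for $1\le i\le n_0$,
$$g_{iq}(\xi_{iq})=M_0\eta(x+iv)^\alpha+(\text{affine in }x)+O(wn_0^2n_*^{\alpha-1}).$$
By Lemma 10.1(1), the other times up to $n'$ contribute $O(wn_0n_*^{\alpha-2})$ to $W_{n'}$. So (10.7) becomes
$$L(x)=(\text{affine in }x)+\tau\Big(f(x)+\eta\sum_{i=1}^{n_0}(x+iv)^\alpha\Big)+O(\zeta v),\qquad\tau=M_0^2R'.$$

We have $L^{-1}(x)=-L(-x)$ and $f(x)-f(-x)=2x+\eta[x]^\alpha+O(\eta v)$. Taking odd parts and using (3.1), we find
$$L(x)+L^{-1}(x)=cx+v\eta_1\psi(x/v)+O(\zeta v),\qquad\eta_1=\tau\eta v^{\alpha-1}\asymp wR.$$
Lemma 6.1 gives a map $f_1$ that satisfies the equation of Definition 3.1 with coupling $\eta_1$ and error $O(\zeta)$.

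*Step 4: the new coupling.* Clearly $\eta_1\lesssim1$. Also $\eta_1\gtrsim\kappa n_*$, so $\eta_1\ge2\eta$. We claim that
$$\eta_1\gtrsim\alpha n_*^{-\beta}.\tag{10.8}$$
If $X<\rho$, then $\eta_1\asymp n_*^{-\alpha}$. If $X=\rho$, then $\eta_1\asymp\kappa n_*^{2-\alpha}$, and $v=h_j+O(\sqrt\kappa\rho)$ by Lemma 8.1(3). There are then two possibilities. Either $n_*\gtrsim\kappa^{-1/2}$, and $\eta_1\gtrsim n_*^{-\alpha}$. Or $n_*\asymp q_{j+1}/q$ and $\eta_1\asymp\kappa_{j+1}$, and (10.8) follows from (8.2).

By (10.8), $(\alpha\eta_1)^{20}\gtrsim\alpha^{40}n_*^{-1/10}$. Since $n_*\ge\alpha^{-1000}$, we have $\zeta=o\big((\alpha\eta_1)^{20}\big)$. So $f_1$ is $\eta_1$-admissible. □

*Proof of Main Theorem 2.* Suppose that admissible maps exist. Their couplings have a supremum $\bar\eta\le2$. Take one with $\eta>\bar\eta/2$.

Propositions 9.1 and 10.2 leave only the case of Proposition 10.3. That case produces an admissible map with coupling greater than $\bar\eta$, a contradiction. □

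*Proof of Main Theorem 1.* Let $k$ be so large that Main Theorem 2 holds for $\alpha=1/(2k-1)$, and $\alpha<1/300$. Proposition 6.2 gives (NB), and Proposition 5.4 completes the proof. □

## 11. Concluding remarks

The curvature of a Fermat oval vanishes at only four points. Main Theorem 1 therefore shows that positive curvature cannot be replaced by strict convexity in the Moser–Douady theorem, even for nonsingular algebraic curves.

We have not computed $k_0$, and the proof says nothing about the quartic $X^4+Y^4=1$. Smallness of $\alpha$ is essential in Lemma 7.2, where the contribution of $\psi'''$ is of order $\alpha$ and the competing distortion is essentially of order $\alpha^2$.

The symmetries of the square were used to obtain a reversible return map with a single kick. It is natural to ask whether every analytic convex table with a point of zero curvature has unbounded orbits.
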